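\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fgen}{\mathcal{F}_{\mathit{gen}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Baff}{\mathcal{B}_{\mathit{aff}}}
\newcommand{\Binf}{\mathcal{B}_\infty}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\kb}{\bar\kappa}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Int}{Int}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Polynomials in three variables with one critical value]{Classification of polynomials from $\Cc^3$ to $\Cc$ with one critical value and none at infinity}
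\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f:\Cc^3\to\Cc$ be a non-constant polynomial, with fibers $\F_c=f^{-1}(c)$. We write $\Baff$ for its set of critical values. A value $c$ is \emph{regular at infinity} if $f:f^{-1}(\Delta)\setminus N\to\Delta$ is topologically trivial for some disk $\Delta$ around $c$ and some compact set $N$. The remaining values form the set $\Binf$. Then $\B=\Baff\cup\Binf$ is the \emph{bifurcation set}, the set of values near which $f$ is not a trivial fibration (by \cite{AC} and the gluing of trivializations in \cite{Si}).

Two polynomials are \emph{algebraically equivalent} ($f\sim g$) if they differ by polynomial automorphisms of the source and the target. They are \emph{topologically equivalent} ($f\approx g$) if they differ by homeomorphisms.

In two variables, A.~Bodin \cite{Bo} classified the reduced polynomials with $\B\subset\{0\}$. His classification rests on the case $\Binf=\varnothing$, that is, on the theorems of Abhyankar--Moh--Suzuki \cite{AM,Su} and Za\u{\i}denberg--Lin \cite{ZL}: such a polynomial is equivalent to a variable, to a weighted homogeneous polynomial, or to $g(x)y$. We prove the corresponding theorem in three variables. Weights are always positive.

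\begin{theorem*}
A polynomial $f:\Cc^3\to\Cc$ has at most one critical value and satisfies $\Binf=\varnothing$ if and only if one of the following holds:
\begin{itemize}
\item $f\sim x$;
\item $f\sim\varphi$, where $\varphi$ is weighted homogeneous with an isolated critical point;
\item $\displaystyle f\sim g(x)\,y+\sum_{i=1}^k c_i\,\frac{g(x)}{x-a_i}\,z^{n_i}$, where $g(x)=\prod_{i=1}^k(x-a_i)$, $k\geqslant2$, the $a_i$ are distinct, $c_i\in\Cc^*$ and $n_i\geqslant2$.
\end{itemize}
\end{theorem*}

The hypothesis is purely topological. Nothing is assumed on the leading terms of $f$, on a compactification, or on the type of the critical points. The condition $\Binf=\varnothing$ holds, for instance, for all tame polynomials \cite{Br}.

\begin{corollary*}
A polynomial in three variables which is topologically equivalent to a weighted homogeneous polynomial with an isolated critical point is itself weighted homogeneous in suitable polynomial coordinates. If $\varphi$ is one of the normal forms $A_n,D_n,E_6,E_7,E_8$, then $f\approx\varphi$ implies $f\sim\varphi$.
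\end{corollary*}

The closest published result is the theorem of S.~Kaliman \cite{Ka}, which builds on work of A.~Sathaye \cite{Sa}: a polynomial in three variables whose general fibers are isomorphic to $\Cc^2$ is a variable. Here the fibers are not known in advance, and critical points are allowed. Some bound on the dimension is needed. The counterexample to cancellation in the preprint \cite{OA} gives a polynomial in five variables with $\B=\varnothing$ which is not a variable.

The fiber $\F_0$ is a contractible surface (section \ref{sec:pre}). Theorems of K.~Palka \cite{Pa1} and of M.~Koras and P.~Russell \cite{KR} lead to four possibilities for it (section \ref{sec:zero}). The main work is to pass from this one fiber to the polynomial, because a topological trivialization does not provide a simultaneous compactification of the fibers. Two of the possibilities are excluded in sections \ref{sec:cusp} and \ref{sec:gen}. The other two give the normal forms (sections \ref{sec:cone} and \ref{sec:ruled}). Section \ref{sec:topo} contains the converse and the corollary.

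Several ideas are adapted from earlier work. The cuspidal surfaces of section \ref{sec:cusp} generalize the smooth surfaces of \cite{GM,DP}. The iteration in Lemma \ref{lem:ext} is an algebraic version of one used by B.~Berndtsson and M.~P\u{a}un \cite{BP}, and the use of volumes after it is modelled on J.~Koll\'ar's numerical criteria \cite{Ko2}. Section \ref{sec:cone} uses H.~Pinkham's deformations of negative weight \cite{Pi}. Section \ref{sec:ruled} combines a descent in the manner of \cite{Sa} with L.~Rudolph's proof of the Abhyankar--Moh theorem by knot signatures \cite{Ru}.

\section{Preliminaries}
\label{sec:pre}

Until section \ref{sec:topo} we assume $\Baff\subset\{0\}$ and $\Binf=\varnothing$. We put $X=\Cc^3$, $A=\Cc[X]$, $t=f$, $\Kk=\Cc(t)$ and $A_\Kk=A\otimes_{\Cc[t]}\Kk$. The generic fiber is $\Fgen=\operatorname{Spec}A_\Kk$. Over $\bar\Kk$ it is isomorphic, as a scheme, to a very general $\F_c$. Let $\Omega$ be the standard volume form of $X$ and let $\omega=\Omega/df$ be the induced form on the fibers. When $c$ is fixed, $\bar\psi$ is the restriction of $\psi\in A$ to $\F_c$.

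A \emph{line} is a closed curve isomorphic to $\Cc$. An affine surface is \emph{ruled} if it has a $\Cc$-fibration over an affine curve. It is a \emph{cone} if its ring is positively graded. We write $\kb$ for the logarithmic Kodaira dimension of a resolution, and $M_c$ for the link at infinity of $\F_c$.

\begin{lemma}\label{lem:top}\leavevmode
\begin{enumerate}
\item $\F_c$ is smooth for $c\neq0$, and $\F_0$ is normal and contractible.
\item Fix $c$ and a large ball $B_R$, and put $C_t=\F_t\cap B_R$. For $t$ near $c$, the inclusions of $\partial C_t\cong M_c$ and of $M_t$ in $\F_t\setminus\Int C_t$ are homotopy equivalences.
\item For $t\ne0$, $\F_t$ is simply connected, and $H_2(\F_t)$ is the sum of the Milnor lattices of the singular points of $\F_0$. We call $\mu$ its rank.
\item The oriented manifolds $M_c$ are all diffeomorphic to $M=M_0$, and the groups $H_1(M_c)$ form a constant local system on $\Cc$.
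\end{enumerate}
\end{lemma}

\begin{proof}
A function is not topologically trivial at a critical point \cite{AC}. So the critical set of $f$ is compact, hence finite, and $\F_0$ is normal.

Let $\theta_t$ be the trivialization at infinity, with $\theta_c=\mathrm{id}$, and let $R<R_1<R_2<R_3$. For $t$ near $c$,
$$\F_t\setminus B_R\supset\theta_t(\F_c\setminus B_{R_1})\supset\F_t\setminus B_{R_2}\supset\theta_t(\F_c\setminus B_{R_3}).$$
The composite of two consecutive inclusions is a homotopy equivalence, hence so is each inclusion. The second set is a product neighborhood of infinity, with a cross-section homotopic to $\partial C_t$. This proves (2).

The same argument for a small tube gives $f^{-1}(\Delta)\simeq f^{-1}(\Delta)\cap B_R\simeq\F_0$. Also $f^{-1}(\Delta)\simeq X$, since $\B\subset\{0\}$. This proves (1).

For small $t$, the set $C_t\simeq\F_t$ is obtained from the contractible set $C_0$ by inserting simply connected Milnor fibers, which gives (3).

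By (2), $M_t$ and $M_c$ are $h$-cobordant. Oriented $h$-cobordant graph manifolds are orientation-preservingly diffeomorphic \cite{Tu,KS}, so (4) follows.
\end{proof}

In particular all fibers are irreducible and have only constant units. We shall often use that \emph{a closed curve of $\F_t$ with non-zero class in $H^2(\F_t)$ meets $C_t$}.

We collect the results on open surfaces that we need.

\begin{theorem}\label{th:surf}
Let $V$ be a normal affine surface.
\begin{enumerate}
\item \cite[Theorem 1.2]{Pa1} If $V$ is contractible and has a non-quotient singularity, then $V$ is a cone.
\end{enumerate}
Suppose now that $V$ has at most quotient singularities, with local groups $G_o$.
\begin{enumerate}\setcounter{enumi}{1}
\item \cite{KR,MS} If $V$ is contractible and $\kb(V)=-\infty$, then $V$ is ruled or $V\cong\Cc^2/G$ for a finite linear group $G$.
\item (Bogomolov--Miyaoka--Yau inequality; see \cite{Mi}, \cite[\S2]{Pa2}.) If $\kb(V)\geqslant0$, then $\chi(V)\geqslant\sum_o(1-1/|G_o|)$. The inequality is strict if $\kb(V)=2$.
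\item \cite{Mi,MS} If $\kb(V)=1$, the Iitaka fibration of $V$ is a $\Cc^*$-fibration. Every fiber of a $\Cc^*$-fibration is a disjoint union of contractible curves and at most one $\Cc^*$. Every fiber of a $\Cc$-fibration is a disjoint union of lines.
\end{enumerate}
\end{theorem}

Thus $\F_0$ is a cone or has at most Du Val singularities. In both cases the local monodromies of $f$ have finite order.

By a \emph{completion} we mean a projective one which is smooth along its boundary $D$, with $D$ a simple normal crossing divisor. We identify $D$ with its weighted dual graph.

\begin{lemma}\label{lem:tree}
The boundary of a completion of $\F_c$ is a tree. Its intersection form is non-degenerate, with one positive eigenvalue. If $\F_0$ has at most Du Val singularities, its boundary curves are rational and $\Pic\F_0=0$.
\end{lemma}

\begin{proof}
The boundary of a cone is star-shaped and the claims are standard. In the Du Val case, the minimal resolution $\tilde\F_0$ is simply connected, and its $H_2$ is generated by the exceptional curves. So $H^2(\tilde\F_0)$ is pure of weight $2$, and the boundary is a tree of rational curves. Moreover $\Pic\tilde\F_0$ injects in $H^2(\tilde\F_0)$, whence $\Pic\F_0=0$.

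For $c\neq0$, the number of cycles of $D$ is $\dim\mathrm{Gr}^W_4H^2(\F_c)$. At any value $c$, restriction from the limit of the $H^2(\F_t)$ to the limit of the $H^2(C_t)$ is a morphism of mixed Hodge structures. It is bijective by Lemma \ref{lem:top}, and the monodromy has finite order. Hence $H^2(\F_c)$, for $c\ne0$, has the same weights as the cohomology of the Milnor fibers. These weights are at most $3$, so $D$ is a tree. Finally $H_1(\F_c)=0$ implies that the components of $D$ are numerically independent, and the Hodge index theorem applies.
\end{proof}

A \emph{node} is a component of positive genus or of valence at least $3$. A \emph{twig} is a chain of non-nodes going from a tip to a node. A tree is \emph{minimal} if no non-node has weight $-1$, and \emph{reduced} if all non-nodes have weight $\leqslant-2$. For trees with non-degenerate form, Neumann's plumbing calculus \cite[\S\S2--5]{Ne} gives the following.
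\begin{itemize}
\item[(N1)] The link of a non-empty reduced tree is irreducible and is not $S^3$. It is a lens space only if the tree is a chain of rational curves.
\item[(N2)] Two reduced trees with the same oriented link are isomorphic, provided one of them has only rational curves or has a single node.
\item[(N3)] A minimal boundary which is not reduced has, after some blow-ups, a non-node of weight $0$. This curve is the fiber at infinity of a $\Cc$- or $\Cc^*$-fibration. Removing it, by splitting or by $0$-chain absorption, removes a hyperbolic plane from the form. What remains is a negative definite forest, and the link is the connected sum of the links of its trees.
\end{itemize}

\begin{lemma}\label{lem:graph}
Suppose that a minimal boundary $D_0$ of $\F_0$ is reduced. Then every minimal boundary of every $\F_c$ is isomorphic to $D_0$ as a weighted tree, and no $\F_c$ is ruled.
\end{lemma}

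\begin{proof}
Suppose some boundary of $\F_c$ has a non-node of weight $0$, as happens when $\F_c$ is ruled. By (N3) and (N1), $M$ is the link of a negative definite reduced tree. By (N2) this tree is $D_0$, which is not negative definite. So minimal boundaries of $\F_c$ are reduced, and (N2) applies again.
\end{proof}

The next two lemmas compare $X$ with explicit models. They remain valid after a base change.

\begin{lemma}\label{lem:alg}
Let $O$ be a principal ideal domain, and let $A'\subset A''$ be torsion-free $O$-algebras with the same generic fiber. If $A'/\tau A'\to A''/\tau A''$ is injective for every prime $\tau$ of $O$, then $A'=A''$.
\end{lemma}

\begin{proof}
The module $A''/A'$ is both torsion and torsion-free.
\end{proof}

\begin{lemma}\label{lem:disk}
Let $x\in A$ be non-constant on $\F_c$, and let $\Phi$ be a component of a general fiber $\{\bar x=\lambda\}$. Let $\Phi_t$ be the component of $C_t\cap\{x=\lambda\}$ which deforms $\Phi\cap B_R$, for $R$ large. Suppose that for $t\neq c$ near $c$, $\Phi_t$ lies in an open subset of the curve $\F_t\cap\{x=\lambda\}$ which is a disk (respectively a punctured disk). Then $\Phi\cong\Cc$ (respectively $\Phi\cong\Cc$ or $\Cc^*$).
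\end{lemma}

\begin{proof}
The domain $\Phi_t$ is planar. By the maximum principle for the norm of $\Cc^3$, none of its holes is a compact disk of the curve. So every hole contains the puncture.
\end{proof}

\section{The zero fiber}
\label{sec:zero}

Let $a,b\geqslant2$ be coprime. In the plane with coordinates $p,q$, put
$$u=p^a-q^b,\qquad\Gamma=\{u=0\},\qquad U=\Cc^2\setminus\Gamma,\qquad j=p^a/q^b.$$
Then $j:U\to\Pp^1\setminus\{1\}$ is a $\Cc^*$-fibration with two multiple fibers, of multiplicities $a$ and $b$, and $\kb(U)=1$. We call a normal affine surface $V$ \emph{cuspidal} if there is a morphism $(p,q):V\to\Cc^2\setminus\{0\}$ which is an isomorphism over $U$, and which contracts the non-empty curve $V\setminus U$ to finitely many points.

\begin{proposition}\label{prop:zero}
Either $\F_0$ is a cone which is not a cyclic quotient of $\Cc^2$, or it has at most Du Val singularities and
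\begin{itemize}
\item it is ruled,
\item or it is cuspidal,
\item or $\kb(\F_0)=2$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{th:surf} we may assume that $\F_0$ has at most Du Val singularities and that $\kb(\F_0)\in\{0,1\}$.

\medskip\noindent\emph{First case: $\kb(\F_0)=0$.}
Run the logarithmic minimal model program on a completion. Suppose it contracts only boundary curves. Then some logarithmic form $\psi\omega^m$ has no zero on $\F_0$, so $\psi$ is constant and $\omega$ is logarithmic. By Deligne's theorem its class in $H^2(\tilde\F_0,\Cc)$ is non-zero. This is absurd, since it vanishes on the exceptional curves.

So the program contracts a first curve meeting $\F_0$. This curve is smooth and rational, and by the connectedness lemma it meets the boundary in one point. Hence it is the closure of a line $E$. Its image is a plt point of the boundary, where the pair is a cyclic quotient of $(\Cc^2,\text{line})$. The local complement of the boundary there has fundamental group $\Zz$. Since $H_1(\F_0)=0$, the Mayer--Vietoris sequence shows that $H_1(V')$ is cyclic, where $V'=\F_0\setminus E$.

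The surface $V'$ is affine with $\chi=0$ and $\kb=0$, so it is smooth by Theorem \ref{th:surf}(3). A multiple of $E$ is principal, which gives a non-constant unit on $V'$. Its Stein factorization maps $V'$ onto $\Cc^*$, because $H_1(V')$ is cyclic. The general fiber is $\Cc^*$ by Kawamata's addition theorem \cite{Mi}. As $\chi(V')=0$, every fiber is supported on a $\Cc^*$. As $H_1(V')$ is cyclic, none is multiple. So $V'$ is a $\Cc^*$-bundle over $\Cc^*$, and $H_1(V')$ is $\Zz^2$ or $\Zz\oplus\Zz/2$. This is a contradiction.

\medskip\noindent\emph{Second case: $\kb(\F_0)=1$.}
Let $\pi$ be the Iitaka fibration. Its image is simply connected, so it is $\Cc$ or $\Pp^1$. Since $\chi(\F_0)=1$, exactly one fiber $\Phi$ has a contractible connected component. Then $V'=\F_0\setminus\Phi$ has $\chi=0$, so it is smooth, and it is a Seifert $\Cc^*$-bundle. Its base orbifold is hyperbolic because $\kb(V')\geqslant1$. On the other hand this orbifold becomes simply connected when the point $\pi(\Phi)$ is added, because $\pi_1(\F_0)=1$. So the image of $\pi$ is $\Pp^1$, and $V'$ has exactly two multiple fibers, of coprime multiplicities $a,b$.

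Since $\Pic\F_0=0$, these fibers have reduced equations $p,q$. We may assume $\pi=p^a/q^b$ and $\Phi=\{u=0\}$. The unit $u$ of $V'$ is not constant on the general fiber, for otherwise it would be a regular function on $\Pp^1$. Hence $(p,q):V'\to U$ is a map of Seifert bundles over the same orbifold, of some degree $k\geqslant1$ on the fibers. It is therefore a finite \'etale cover.

The image of $\pi_1(V')$ and the central class of the fiber generate $\pi_1(U)$. So the cover is cyclic, given by $\zeta^k=u$. By normality $\zeta$ is regular on $\F_0$, and we get a birational morphism
$$\F_0\longrightarrow\{p^a-q^b=\zeta^k\}\setminus\{0\}.$$
It is surjective on fundamental groups, so $k=1$ by Mumford's smoothness criterion. Finally no component of $\Phi$ dominates $\Gamma$. Otherwise the general lines of $\Cc^2$ would lift to $\F_0$, giving $\kb=-\infty$. Thus $\F_0$ is cuspidal.
\end{proof}

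\section{Case of a cuspidal fiber}
\label{sec:cusp}

Let $V$ be cuspidal. Let $L\subset\Pp^2$ be the line at infinity, and let $S'\to\Pp^2$ be the minimal embedded resolution of $\bar\Gamma\cup L$. The minimal resolution of $V$ is open in a surface $S$ obtained from $S'$ by blow-ups above $\Gamma\setminus\{0\}$. The total transform of $\bar\Gamma\cup L$ is a tree, and the boundary of $V$ is a connected part of it. So the components of $V\setminus U$ are homeomorphic to $\Cc$. They are disjoint lines if $V$ is smooth.

The form $dp\wedge dq/u$ is regular along every curve contracted to a smooth point of $\Gamma$. Hence the logarithmic pluricanonical forms of $U$ are regular on the resolution of $V$. So $\kb(V)=1$, and the Iitaka fibration is the surjection $j:V\to\Pp^1$. It is the only $\Cc^*$-fibration of $V$. In particular $V$ has no $\Cc$- or $\Cc^*$-fibration over an affine curve.

\begin{lemma}\label{lem:uniq}
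A morphism $(p',q'):V\to\Cc^2$ which is an isomorphism over $U$ coincides with $(p,q)$, up to scaling the coordinates.
\end{lemma}

\begin{proof}
Let $U'\subset V$ be the new copy of $U$, with its functions $j',u'$. The general fibers of $j'$ in $U'$ are closed in $V$, since $V$ is not covered by images of $\Cc$. So $j'$ is a $\Cc^*$-fibration of $V$ and has the same fibers as $j$. The curve $V\setminus U'$ is a union of components of fibers, and it contains all those which are not $\Cc^*$. Thus $U'\subset U$. Both are unions of irreducible fibers over an affine line, so $U'=U$. Comparing multiple fibers gives $j'=j$, and comparing units shows that $u'/u$ is constant. This determines $p'^a$ and $q'^b$.
\end{proof}

\begin{lemma}
If $\F_0$ is cuspidal, then every $\F_c$ is cuspidal, with the same $a,b$.
\end{lemma}

\begin{proof}
By (N3) the minimal boundary of $\F_0$ is reduced. By Lemma \ref{lem:graph}, $\F_c$ has a completion with the same tree as the boundary in $S$. In this completion, contract the curves which correspond to the exceptional curves of $S'\to\Pp^2$. The curve corresponding to $L$ becomes a smooth rational curve of self-intersection $1$. It defines a birational morphism to $\Pp^2$.

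The curve $\Gamma_c$ corresponding to $\bar\Gamma$ has the degree, the arithmetic genus and the singularity types of $\bar\Gamma$. By the genus formula it maps isomorphically onto its image. By \cite{ZL}, the affine part of this image is $\Gamma$ in suitable coordinates. Every connected exceptional curve meets $\Gamma_c$, because $\F_c$ is affine and its boundary is connected. None lies over the cusp, as this would lower the arithmetic genus. Finally $u$ has zeros on $\F_c$, as it is not constant.
\end{proof}

\begin{proposition}
The fiber $\F_0$ is not cuspidal.
\end{proposition}

\begin{proof}
Suppose it is. By Lemma \ref{lem:uniq} the divisors of $p$ and $q$ on the generic fiber are defined over $\Kk$. As $A$ is factorial, we may take $p,q\in A$, not divisible by any $t-c$. The cuspidal curve then has an equation $\alpha p^a=\beta q^b$, with coprime $\alpha,\beta\in\Cc[t]$.

Fix $c$. As long as $p$ is constant on $\F_c$, subtract this constant and divide by $t-c$. The process stops, since each step divides $dp\wedge df$ by $t-c$. We obtain $p'$, and likewise $q'$, non-constant on $\F_c$. Let $u'\in\Cc[t][p',q']$ be the primitive equation of the curve. Its reduction at $c$ has the form $\Lambda_1(p')-\Lambda_2(q')$. One of the $\Lambda_i$ has degree at most $1$, unless
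\begin{equation}\label{eq:good}
p'=p,\qquad q'=q,\qquad\alpha(c)\beta(c)\neq0.
\end{equation}

Suppose that $(p',q')$ maps $\F_c$ to a curve. This curve is not parallel to an axis, so it is not a multiple component of $\{\Lambda_1=\Lambda_2\}$. Near a general point of it, and for $t$ near $c$, the line $p'=\lambda$ therefore meets $\{u'=0\}$ at most once. Lemma \ref{lem:disk} gives a $\Cc$- or $\Cc^*$-fibration of $\F_c$ over an affine curve, which is impossible.

So $\bar p',\bar q'$ are algebraically independent. Apply Lemma \ref{lem:alg} over the local ring at $c$, after inverting $u'$. It shows that $(p',q'):\F_c\to\Cc^2$ is an isomorphism over the complement of $\{\Lambda_1=\Lambda_2\}$. This complement has $\kb\geqslant1$, so both $\Lambda_i$ have degree at least $2$. Thus \eqref{eq:good} holds for every $c$, and we may take $\alpha=\beta=1$. By Lemma \ref{lem:uniq}, $(p,q)$ maps all of $X$ to $\Cc^2\setminus\{0\}$.

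For general $t$, let $E_1,\dots,E_r$ be the lines of $\F_t\setminus U$, and let $\lambda_i(t)\in\Gamma\setminus\{0\}\cong\Cc^*$ be their images. These are algebraic functions of $t$. The only relation between the $E_i$ in $H^2(\F_t,\Qq)$ is given by $\dv u$. So for $r\geqslant2$ their classes are non-zero and distinct. Then each $E_i$ meets $C_t$ near every value $c$, and is fixed by the monodromy around every $c\ne0$. The same holds for $r=1$, because $u$ has zeros on every fiber. Hence $\lambda_i$ has a limit in $\Cc^*$ at every $c$, and is unramified outside $0$. It is a polynomial without zeros in a root of $t$, so it is constant.

Thus $(p,q)$ contracts every component of $\{u=0\}\subset X$ to a smooth point of $\Gamma$. A non-zero logarithmic pluricanonical form of $U$ then pulls back to one on a general affine plane of $X$. This contradicts $\kb(\Cc^2)=-\infty$.
\end{proof}

\section{Case of general type}
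\label{sec:gen}

Let $W_m(c)$ be the space of $\psi\in\OO(\F_c)$ such that $\psi\omega^m$ is logarithmic at infinity, that is, has poles of order at most $m$ along the boundary of a completion. Let $\W_m$ be the $\Cc[t]$-module of those $\Psi\in A$ which have this property on $\Fgen$. It is saturated in the free module $A$. So its image $G_m(c)\subset\OO(\F_c)$ has dimension equal to the rank of $\W_m$.

\begin{lemma}\label{lem:ext}
Let $\psi\in W_m(c)$. Suppose that $\F_c$ has at most Du Val singularities, or that $\psi$ does not vanish at its singular points. Then $\psi\in G_m(c)$.
\end{lemma}

\begin{proof}
Assume $\psi\ne0$. Fix a completion of $\Fgen$, with boundary valuations $v_1,\dots,v_r$. Let $\Psi\in A$ be any extension of $\psi$. Choose a smooth model $\bar X$, projective over $\Cc$, which dominates the closure of the graph of $f$ in $\Pp^3\times\Cc$ and on which the $v_i$ are divisors. The pull-back $H$ of the plane at infinity is nef and big over $\Cc$. Let $D_\infty$ be its support, and let $F$ be the strict transform of $\F_c$. Put
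$$\sigma=\Psi\,\Omega^m/(f-c)^m,\qquad\Theta=\tfrac1m\dv\sigma+D_\infty+F.$$
Then $\Theta\sim_\Qq K_{\bar X}+D_\infty+F$, and $\Theta$ does not contain $F$. We take $\Theta\cup D_\infty\cup F$ with simple normal crossings. Under the second hypothesis we make an exception for the singular points of $\F_c$, which are left untouched; they lie outside $\Theta\cup D_\infty$.

Let $G$ be $(m-1)\Theta$, rounded up along $D_\infty$ and rounded down elsewhere. Put $\mathcal L=m(K_{\bar X}+D_\infty+F)-G$. Then
$$\mathcal L-F\sim_\Qq K_{\bar X}+\big(D_\infty+(m-1)\Theta-G-\varepsilon H\big)+\varepsilon H.$$
For small $\varepsilon>0$ the middle term has coefficients in $[0,1)$. By Kawamata--Viehweg vanishing, every section of $\mathcal L|_F$ extends to $\bar X$.

The residue of $\sigma$ is $\psi\omega^m$, a regular section of $m(K_F+D_\infty|_F)$ with divisor $m\Theta|_F$. So $\Theta\geqslant0$ near $F$. As $m\Theta$ is integral, $G\leqslant m\Theta$ near $F$. The residue is therefore a section of $\mathcal L|_F$, and it extends. The extension corresponds to a function $\Psi'$ whose divisor $\Theta'$ satisfies $m\Theta'\geqslant G$. We have $G\geqslant0$ along the prime divisors of $X$, so $\Psi'\in A$, and $\Psi'$ extends $\psi$.

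Let $\theta_i,\theta_i'\in\frac1m\Zz$ be the coefficients of $\Theta,\Theta'$ at $v_i$. They satisfy $\theta_i'\geqslant\frac{m-1}m\theta_i$. After finitely many repetitions all $\theta_i$ are non-negative, and this means $\Psi\in\W_m$.
\end{proof}

Suppose that $\F_0$ is a cone, not a cyclic quotient. It is isomorphic to a weighted homogeneous hypersurface, of degree $d$ for coprime weights $w_1,w_2,w_3$. Put $e=d-w_1-w_2-w_3$. Then $e=-1$ for the types $D$ and $E$, $e=0$ for the simple elliptic singularities, and $e>0$ otherwise.

In the rest of this section we assume one of the following:
\begin{itemize}
\item[(a)] $\F_0$ has at most Du Val singularities and $\kb(\F_0)=2$;
\item[(b)] $\F_0$ is a cone with $e>0$.
\end{itemize}
In both cases Lemma \ref{lem:graph} applies. Let $(V_c,B_c)$ be the minimal completion of $\F_c$ with its twigs contracted, and put $P_c=\dv\omega+B_c$. Then $W_m(c)=H^0(V_c,mP_c)$. The divisor $P_c$ is supported on $B_c$. By adjunction its coefficients depend only on the tree, so $P^2=P_c^2$ is independent of $c$. In case (b), $B_c$ is irreducible and $P_c=eB_c$ is ample.

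Lemma \ref{lem:ext} gives $W_m(c)\subset G_m(c)$ for all $c$. In case (b) this uses that $1\in W_m(0)$, so that $W_m(0)$ is spanned by functions not vanishing at the vertex.

In case (a), call an irreducible curve $E\not\subset B_c$ \emph{bad} if $P_c\cdot E\leqslant0$.

\begin{lemma}\label{lem:nef}
There is no bad curve on $V_0$, nor on the geometric generic fiber. Every $P_c$ is nef and big, and $W_m(c)=G_m(c)$.
\end{lemma}

\begin{proof}
Consider first case (a). If a component $D$ of $B_c$ meets $\beta$ other components and twigs of determinants $d_i$, then
\begin{equation}\label{eq:adj}
P_c\cdot D=-2+\beta+\sum(1-1/d_i).
\end{equation}
This is non-negative if $\beta\geqslant1$. If $\beta=0$ it is positive, because $D$ is ample and $P_0$ is big.

When $P_c$ is big, a bad curve $E$ has $E^2<0$ and $K\cdot E<0$. It is then smooth and rational, and it meets $B_c$ in one point by the connectedness lemma. So $E\cap\F_c$ is a line. By Theorem \ref{th:surf}(3), $\F_0$ contains no line, since the complement would have $\chi=0$ and $\kb=2$. Hence $P_0$ is nef and $P^2>0$. All the $P_c$ have the same positive degree on a fixed ample combination of boundary curves, so all are big.

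By abundance, $W_m(0)$ is free and embeds $\F_0$ for some $m$. Hence $\W_m$ defines a morphism near $C_0$, which is quasi-finite on the fibers of $f$. A bad curve on a general $V_t$ lies in the base locus of $\W_m$ or is contracted by it. So for small $t$ it avoids $C_t$. By Lemma \ref{lem:top}(2) its loop at infinity is then trivial in $\pi_1(M)$.

But $M$ is aspherical, because \eqref{eq:adj} excludes the platonic stars. The loop is a positive combination of the meridians at one point of the normal crossing boundary. It is thus a non-zero class in an incompressible torus, or a positive power of a Seifert fiber, regular or exceptional. So it has infinite order. This shows that the generic fiber has no bad curve.

In both cases, therefore, $\dim G_m(c)=\frac12P^2m^2+O(m)$. If $N$ is the negative part of the Zariski decomposition of $P_c$, the volume of $P_c$ is $P^2-N^2$. So $N=0$.

Suppose $\psi\in G_m(c)\setminus W_m(c)$. After taking a power of $\psi$, we may assume that $|mP_c|$ is free and birational. On a resolution, the moving part of the system spanned by $W_m(c)$ and $\psi$ is a nef divisor $mP_c+N'$ with $N'>0$. By the Hodge index theorem its square exceeds $m^2P^2$. The algebra generated by this system would then grow faster than $\bigoplus_kG_{km}(c)$, which contains it.
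\end{proof}

So $\Y=\operatorname{Proj}\bigoplus\W_m$ is a flat projective family over $\Cc$. Its fiber $Y_c$ is obtained from $V_c$ by contracting the curves on which $P_c$ is trivial, and there is a morphism $X\to\Y$. Let $\D_c\subset Y_c$ be the image of $B_c$, and let $\D$ be the closure of the generic boundary. The divisor $\dv\omega+\D$ is that of a rational section of the $\Qq$-line bundle $\OO(1)$, and this section has divisor $\dv\omega+\D_c$ on $Y_c$. Hence $K_\Y+\D$ is $\Qq$-Cartier and relatively ample, and $\D|_{Y_c}=\D_c$. Thus $(\Y,\D)$ is a stable family in the sense of \cite{Ko2}, over $\Cc$ in case (a) and over $\Cc^*$ in case (b).

\begin{lemma}\label{lem:loctriv}
Over $\Cc^*$, the family $(\Y,\D)$ is analytically trivial near each of its points.
\end{lemma}

\begin{proof}
Let $c\ne0$. At a plt point of $\D_c$, the index one cover of $(Y_c,\D_c)$ is $(\Cc^2,\text{line})$. So the family is locally trivial there, and $\D$ is $\Qq$-Cartier. This settles case (b).

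In case (a) we first show that $V_c$ has no bad curve. Such a curve $E$ cannot map to a plt point. Indeed, the preimage of $\D$ in $X$ would have codimension one along $E$, although it misses $\Fgen$ and contains no fiber.

The non-plt points of $Y_c$ can be read from the tree. By \eqref{eq:adj}, each is a crossing of two boundary curves, or the image of a chain $\Lambda$ of curves of weights $-b_i\leqslant-2$, possibly with two $(-2)$-tips attached at one end. Without bad curves, the image of $\Lambda$ is a quotient singularity of embedding dimension $3+\sum(b_i-2)$.

A bad curve over such a point is, on the smooth completion, a $(-1)$-curve meeting $\Lambda$ once and transversally. Contracting it lowers $\sum(b_i-2)$ by one. Further contractions in the chain do not raise this sum, unless the point becomes smooth. So a bad curve strictly lowers the embedding dimension.

On the other hand, the non-plt points of the general fiber specialize to distinct non-plt points of $Y_c$, since intersections of unions of log canonical centers are reduced \cite[Chapter 7]{Ko1}. The two fibers have equally many such points, and embedding dimension is upper semicontinuous. So there is no bad curve.

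It follows that $Y_c\setminus\D_c=\F_c$, and that the intersection numbers of $K$ and $\D_c$ are independent of $c$. For divisible $k$, the two sides of the inclusion $\OO(k\D)|_{Y_c}\subset\OO(k\D_c)$ then have the same Euler characteristic. They are equal, so $\D$ is $\Qq$-Cartier.

At a non-plt point, take the finite cover, \'etale in codimension one, on which $K$ and $\D$ are Cartier. Its special fiber is $xy=z^n$ with boundary $z=0$. So the cover is $xy=h(z,t)$ with boundary $z=0$. The contribution of the point to $\chi(\F_t)-\chi(\F_c)$ is the number of non-zero roots of $h(\cdot,t)$, divided by the degree of the cover. Since $\chi(\F_t)=\chi(\F_c)$, there are no such roots. So $h$ is $z^n$ times a unit, and the cover is trivial. Averaging a trivializing vector field shows that the quotient is trivial too.
\end{proof}

\begin{proposition}\label{prop:gen}
The pairs $(Y_c,\D_c)$, $c\ne0$, are all isomorphic, and case \textup{(a)} does not occur.
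\end{proposition}

\begin{proof}
By Lemma \ref{lem:loctriv}, resolving fiberwise gives a log smooth family over a finite \'etale cover of $\Cc^*$. C.~Wei and L.~Wu \cite{WW} proved the following: if a log smooth family of log canonical pairs of log general type has a relative good minimal model, and its log canonical models have maximal variation, then its base is of log general type. Since $\Cc^*$ is not of log general type, the moduli map of $(\Y,\D)$ is constant.

In case (a) the family is stable over $\Cc$. Stable pairs have a separated moduli stack and finite automorphism groups \cite{Ko2}, so the family is trivial. Then $\Cc^3$ dominates $\F_1$, which is impossible as $\kb(\F_1)=2$.
\end{proof}

\section{Case of a cone}
\label{sec:cone}

Now $\F_0$ is a cone, not a cyclic quotient, and $e$ is arbitrary. By Lemma \ref{lem:graph} no fiber is ruled, and every minimal boundary has a single node $Z_c$. As before, $(V_c,Z_c)$ is obtained by contracting the twigs, and $K+Z_c\sim eZ_c$. The pole order along the node defines a degree on each $\OO(\F_c)$ and on $A_\Kk$. Let $A_m\subset A$ be the submodule of elements of degree at most $m$.

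\begin{lemma}\label{lem:filt}
For all $c$ and all multiples $m$ of $\max(e,1)$, the image of $A_m$ in $\OO(\F_c)$ is $\OO(\F_c)_{\leqslant m}$. The pairs $(V_c,Z_c)$ thus form a projective family, and those with $c\neq0$ are isomorphic.
\end{lemma}

\begin{proof}
For $e>0$ we have $A_{em}=\W_m$, and this was proved in section \ref{sec:gen}. Let $e\leqslant0$, and let $(V,Z)$ be the geometric generic pair. By Kawamata--Viehweg vanishing, $H^1(V,mZ)=0$ for $m\geqslant0$. So the graded ring of the degree filtration is $\bigoplus H^0(Z,\lfloor mZ|_Z\rfloor)$.

This ring is determined by the tree and, for $e=0$, by the $j$-invariant of $Z$. That invariant is constant, since the monodromy on $H_1(Z,\Qq)=H_1(M,\Qq)$ is trivial. So the graded ring is $\bar\Kk[x,y,z]/(\varphi)$, where $\varphi\in\Cc[x,y,z]$ has the same weights and Milnor number as $\F_0$. After a finite base change, the generic fiber therefore has an equation
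\begin{equation}\label{eq:versal}
\varphi(x,y,z)+\sum a_i\,m_i(x,y,z)=0,
\end{equation}
where the $m_i$ are the elements of degree $<d$ in a monomial basis of the Milnor algebra.

Let $\tau$ be a local parameter at a point above $c$. After a further base change, rescale $x,y,z$ and the $a_i$ by powers of $\tau$ according to their weights. We can arrange that all of them are regular along $\F_c$, and that they do not all vanish there. We get a morphism from the pull-back of $X$ to the family $(Y_\tau)$ defined by \eqref{eq:versal}, which is an isomorphism for small $\tau\neq0$. The surface $Y_0$ is irreducible, with isolated singularities.

Suppose $\F_c$ maps to a point $o\in Y_0$. Then $C_t\subset\F_t$ factors through the Milnor fiber of $(Y_0,o)$. By Lemma \ref{lem:top} the Milnor number at $o$ is at least $\mu$. But the $\mu$-constant stratum of $\varphi$ meets the space of deformations \eqref{eq:versal} only at the origin \cite{Va}. So all $a_i(0)$ vanish and $o=0$, against our normalization.

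Suppose $\F_c$ maps to a curve. Then $Y_0$ is smooth at a general point of this curve, and Lemma \ref{lem:disk} shows that $\F_c$ is ruled. This is also impossible.

So $\F_c$ dominates $Y_0$, and the morphism is an isomorphism by Lemma \ref{lem:alg}. This proves the first assertion.

For the last assertion, pass to a finite cover $\Cc^*\to\Cc^*$ on which the monodromy is trivial. For the types $D$ and $E$, the periods of the residue form identify the base of \eqref{eq:versal} with the quotient of the complexified root space by the Weyl group. The smooth fibers are those for which no root has period zero \cite{Lo}. So the ratio $\alpha/\beta$ of the periods of two roots is an algebraic unit on $\Cc^*$, that is, a monomial. If $\alpha+\beta$ is a root, then $1+\alpha/\beta$ is also a monomial, so $\alpha/\beta$ is constant. The Dynkin diagram is connected. Hence the period point is constant up to scale, and the fibers are isomorphic.

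For $e=0$, $V_c$ is a del Pezzo surface and $Z_c$ is a smooth anticanonical curve. After a further cover, the family is the blow-up of $\Pp^2$ at points moving on a constant elliptic curve. These points, and the line bundle embedding the curve, define morphisms from $\Cc^*$ to elliptic curves. So they are constant.
\end{proof}

\begin{proposition}\label{prop:cone}
The polynomial $f$ is weighted homogeneous in suitable coordinates.
\end{proposition}

\begin{proof}
The group $\operatorname{Aut}(V_1,Z_1)$ is linear algebraic. It contains no additive group, as $\F_1$ is not ruled. A subgroup $\Cc^*$ would fix the node pointwise and make $\F_1$ a smooth cone, hence a plane. So the group is finite. Lemma \ref{lem:filt} then gives $X\setminus\F_0\cong(\F_1\times\Cc^*)/(\Zz/n)$ for some $n$. We obtain an action of $\Cc^*$ on $X\setminus\F_0$. Its generator $\xi$ satisfies $\xi t=nt$ and preserves each $A_m[1/t]$.

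Let $k\geqslant0$ be minimal with $t^k\xi$ regular on $X$. Let $\delta$ be the derivation it induces on the graded ring $R=\OO(\F_0)$. By Lemma \ref{lem:filt}, $\delta$ preserves $R_{\leqslant m}$ for all divisible $m$, so it has degree at most $0$. Since $\F_0$ is neither ruled nor toric, the identity component of the group of graded automorphisms of $R$ is $\Cc^*$. So the part of degree $0$ of $\delta$ is $\lambda$ times the Euler derivation, for some $\lambda\in\Cc$.

Suppose $k\geqslant1$, so that $\delta\neq0$. A generator of the determinant of the free module $A_m$ is an eigenvector of the action. So the matrix of $\xi$ in a basis of $A_m$ has constant trace, and $\delta$ has trace $0$ on $R_{\leqslant m}$. Hence $\lambda=0$. Then $\delta$ lowers degrees and is locally nilpotent, so $\F_0$ is ruled. This contradiction shows that $k=0$.

Thus $\Cc^*$ acts on $X$ and fixes the singular point $o$ of $\F_0$. Since $T_oX=T_o\F_0$, the weights on the cotangent space at $o$ are positive multiples of $\lambda$. The function $f$ vanishes at $o$ and has weight $n>0$, so $\lambda>0$. Now $A$ embeds in its completion at $o$, so $A$ is positively graded with only constants in degree $0$. Three homogeneous elements lifting a basis of the cotangent space generate $A$. They are the required coordinates.
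\end{proof}

\section{Case of a ruled fiber}
\label{sec:ruled}

Now $\F_0$ is ruled, with at most Du Val singularities. A surface with a function $x$ is \emph{of type} $(n_1,\dots,n_k)$, where $k\geqslant0$ and $n_i\geqslant2$, if its ring is generated by
\begin{equation}\label{eq:type}
x,\quad w,\quad\frac{P_1(w)}{x-a_1},\ \dots,\ \frac{P_k(w)}{x-a_k},
\end{equation}
with distinct $a_i$ and with $P_i$ monic of degree $n_i$. Put $g=\prod(x-a_i)$. The form $dx\wedge dw/g$ has no zeros. If the surface is smooth, each line $\{x=a_i,\ w=\text{a root of }P_i\}$ has a non-zero class in $H^2$.

Such a surface has a boundary made of a section, to which are attached a tip of weight $0$ and tips of weights $-n_i$. Its link is a sum of $k$ lens spaces, with group $\Zz/n_1*\dots*\Zz/n_k$. In this group, a loop on which $x$ describes a large circle is a product of one generator of each factor.

\begin{lemma}\label{lem:type}
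Every $\F_c$ is ruled, and all rulings of all the $\F_c$ are of one and the same type $(n_1,\dots,n_k)$. For $c=0$ each $P_i$ has a single root.
\end{lemma}

\begin{proof}
The base of a ruling is simply connected, so it is $\Cc$. On $\F_0$ the fibers of a ruling are irreducible, since $\chi(\F_0)=1$. Suppose the fiber $x=a$ has multiplicity $n\geqslant2$, and normalize the cover $v^n=x-a$. Its fiber $v=0$ is a reduced union of disjoint lines, permuted transitively by $\Zz/n$. The quotient by the stabilizer of a line is \'etale over $\F_0$, so there is only one line. Near it the cover is a product of a disk and $\Cc$, with a linear action. As $\F_0$ is Gorenstein, the quotient is $(x-a)y=w^n$. This gives the assertion for $\F_0$, with singular points $A_{n_i-1}$.

Let $c\ne0$. By (N1) a minimal boundary of $\F_c$ is not reduced, so (N3) gives a $0$-curve. It does not lie between two nodes, for absorbing it and blowing down would leave a reduced tree with a node. So elementary transformations move it to a tip, and $\F_c$ is ruled.

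Take any ruling and complete it with as few vertical boundary curves as possible. The boundary consists of a section, the fiber at infinity, and trees $T_i$ in other fibers. Each $T_i$ is negative definite and reduced; here we use that a $(-1)$-curve of multiplicity one is a tip of its fiber. The links of the $T_i$ are the prime summands of $M$. By (N2), after renumbering, $T_i$ is a single curve of weight $-n_i$. It meets the section, so it has multiplicity one. The other components of its fiber all meet it, as $\F_c$ is affine. So they are $n_i$ disjoint $(-1)$-curves, and contracting them gives \eqref{eq:type}.
\end{proof}

\begin{lemma}\label{lem:galois}
The ring $A_\Kk$ has a presentation \eqref{eq:type} over $\Kk$.
\end{lemma}

\begin{proof}
Take a completion of $\Fgen$ over $\Kk$. After at most one blow-up, the Galois group fixes a vertex of the tree. Contract orbits of non-nodes of weight $-1$, other than this vertex, as long as possible. We claim that the Galois group then acts trivially on the tree.

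Otherwise some element $\sigma$ moves a branch $T$ to another branch $\sigma T$ attached to the same vertex. If $T$ contained a node, this node and its image would both survive in a minimal boundary. But the number of nodes of a minimal boundary is a birational invariant \cite{FKZ}, and here it is at most one. So $T$ is a chain. It is orthogonal to $\sigma T$, so it is negative definite by the Hodge index theorem. Its determinant $\det T$ is thus at least $2$ in absolute value.

By Lemma \ref{lem:top}(4), the meridians of the tips of $T$ and $\sigma T$ are equal in $H_1(M)$, which is the cokernel of the intersection matrix. Let $N$ be the $\Qq$-divisor on $T$ which has degree $1$ on the tip and $0$ on the other curves of $T$. The equality of the meridians means that $N-\sigma N$ is integral. But the coefficient of $N$ at the other end of $T$ is $\pm1/\det T$. This proves the claim.

By Tsen's theorem each boundary curve is now $\Pp^1_\Kk$. So the transformations of the previous proof can be made over $\Kk$.
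\end{proof}

If $k=0$, all fibers are planes and $f\sim x$ by \cite{Ka}. From now on $k\geqslant1$. For a presentation with $x,w\in A$ we put $J=df\wedge dx\wedge dw/\Omega$. It belongs to $A\cap\Kk^*g(x)$.

\begin{lemma}\label{lem:end}
Consider a presentation with $x,w\in A$ and $a_i\in\Cc$, such that no $x-a_i$ vanishes identically on a fiber. Then $P_i\in\Cc[t][w]$ and $P_i/(x-a_i)\in A$. If moreover $J\in\Cc^*g(x)$, then
$$f\sim g(x)y+\sum c_i\frac{g(x)}{x-a_i}z^{n_i},\qquad c_i\in\Cc^*.$$
\end{lemma}

\begin{proof}
Near any value $c$, the lines over $x=a_i$ meet $C_t$, where $w$ is bounded. So the roots of $P_i$ are bounded, and $P_i\in\Cc[t][w]$. The quotient $P_i/(x-a_i)$ lies in $A_\Kk$ and has no pole along a fiber, so it lies in $A$.

Let $g_i$ be the Lagrange polynomials of the points $a_i$, and put $y=\sum g_iP_i/g$. If $J\in\Cc^*g$, then $x$ and $w$ are independent on every fiber. By Lemma \ref{lem:alg}, $X$ is the hypersurface $gy=\sum g_iP_i$ in the space with coordinates $t,x,w,y$.

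For $c\neq0$ the fiber is smooth, so $P_i(c,\cdot)$ has simple roots. For $c=0$ it has a single root, and $\partial_tP_i\neq0$ there since $X$ is smooth. So the curve $P_i=0$ is the line with coordinate $\tau=t^{1/n_i}$. On it $w=r(\tau)$, a polynomial with $r'(0)\neq0$. For each root of unity $\zeta\ne1$ of order dividing $n_i$, the polynomial $r(\tau)-r(\zeta\tau)$ vanishes only at $0$. Hence $r=\beta_i(t)+r'(0)\tau$, and
$$P_i=(w-\beta_i(t))^{n_i}-b_it,\qquad b_i\in\Cc^*.$$
Put $z=w-\sum g_i(x)\beta_i(t)$ and $y'=\big(t-\sum g_iz^{n_i}/b_i\big)/g$. Then $A=\Cc[t,x,z,y']=\Cc[x,z,y']$, and $t$ has the required form.
\end{proof}

It remains to find such a presentation.

\begin{proposition}
If $k\geqslant2$, there is a presentation satisfying all the hypotheses of Lemma \ref{lem:end}.
\end{proposition}

\begin{proof}
Take $x\in A$. Subtracting constants and dividing by factors $t-c$, we make $x$ non-constant on every fiber. Fix $c$. By Lemma \ref{lem:disk}, $\bar x$ is a polynomial of some degree $d$ in a ruling $s$ of $\F_c$.

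Take a loop in $\F_c$ on which $|\bar x|=\rho$ is large and $s$ turns once. Move it to a nearby $\F_t$. For general large $\rho$, the region of $\F_t$ where $|x|$ is close to $\rho$ is the product of an annulus and $\Cc$, and it avoids $C_t$. So the loop is a $d$-th power in $\pi_1(\F_t\setminus C_t)=\pi_1(M_c)$. But in a free product of $k\geqslant2$ cyclic groups, a product of one generator of each factor is not a proper power. Hence $d=1$.

Take $w\in A$, and write $J=\gamma(t)\tilde g(t,x)$ with $\tilde g$ primitive in $\Cc[t][x]$. If $\gamma(c)=0$, then $\bar w$ is a polynomial $r(\bar x)$. Replacing $w$ by $(w-r(x))/(t-c)$ lowers $\deg\gamma$. So we may assume that $\gamma$ is constant.

By Lemma \ref{lem:alg}, $(t,x,w):X\to\Cc^3$ is then an isomorphism over $\{\tilde g\neq0\}$. The ruling $x$ has $k$ degenerate fibers on each $\F_c$, so $\tilde g(c,\cdot)$ has $k$ distinct roots for every $c$. Thus the $a_i$ are polynomials in $t$ with constant differences. A translation of $x$ makes them constant.
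\end{proof}

For $k=1$ the ruling is far from unique, and the degree $d$ may exceed $1$. We write $n=n_1$ and $P=P_1$. Call a presentation \emph{integral} if $a_1=0$, $x,w\in A$, and $x$ is not divisible by any $t-c$. Then $P\in\Cc[t][w]$ and $y=P/x\in A$, and $J=\gamma(t)x$ with $\gamma\in\Cc[t]$.

\begin{lemma}\label{lem:knot}
Consider an integral presentation and a value $c$ with $P(c,w)=w^n$. Suppose that $\bar x,\bar y,\bar w$ are non-constant polynomials in a ruling $s$ of $\F_c$. Let $d=\deg\bar x$ and $d'=\deg\bar y$. Then $d$ is prime to $n$, and one of $d,d'$ divides the other.
\end{lemma}

\begin{proof}
\emph{A concordance.} Write $\F_c=\{sy'=P'(w')\}$, with $P'(0)=0$. Let $E=\{y'=w'=0\}$, a line with coordinate $s$. Its knot at infinity is the core of a Heegaard torus of the lens space $M_c$. It generates $\pi_1(M_c)=\Zz/n$ and lifts to the unknot of $S^3$.

Fix $R$, then take $\rho$ large, then $\rho'$ large, and finally $t$ close to $c$. Put
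$$\Pi_t=\F_t\cap\{|x|\leqslant\rho,\ |y|\leqslant\rho'\}.$$
This set contains $C_t$. As the roots of $P$ are close to $0$, its complement is a product neighborhood of infinity. By Lemma \ref{lem:top}(2), $\Pi_t\setminus\Int C_t$ is an $h$-cobordism between lens spaces.

Extend $w'$ to a polynomial on $X$. Near $E\setminus\{s=0\}$, the surface $w'=0$ is \'etale over the $(s,t)$-plane. Inside it, the annulus $(E\setminus\Int B_R)\cap\{|x|\leqslant\rho\}$ deforms to an annulus properly embedded in the cobordism. Its outer boundary lies in the solid torus $|x|=\rho$ and turns $d$ times around it. So $d$ is prime to $n$. In the universal cover, this boundary lifts to a knot $\mathcal K\subset S^3$ which is concordant to the unknot in a homotopy $S^3\times[0,1]$. Hence the Levine--Tristram signature function of $\mathcal K$ vanishes almost everywhere.

\medskip\noindent\emph{The knot $\mathcal K$.} The solid torus $|x|=\rho$ lifts to a standard solid torus of $S^3$, with coordinates $u=x^{1/n}$ and $v=w/u$. We can parametrize $\mathcal K$ by
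$$u=\sigma^d,\qquad v=\sum_{i\geqslant0}v_i(\sigma)(t-c)^i,\qquad|\sigma|=\rho^{1/nd}.$$
The $v_i$ are meromorphic at $\sigma=\infty$ and do not depend on $\rho$. Since $n\deg\bar w=d+d'$, the function $v_0$ has degree $d'$.

Order the terms $(t-c)^i\sigma^l$ of $v$ by increasing $i$, and then by decreasing $l$. Put $d_0=d$. While $d_{h-1}>1$, select the first term whose exponent $l$ is not divisible by $d_{h-1}$, and put $d_h=\gcd(d_{h-1},l)$. Such a term exists because $\mathcal K$ is embedded.

Let $\zeta^{d_{h-1}}=1$ and $\zeta^{d_h}\neq1$. For $\rho$ large and then $t$ close to $c$, the $h$-th selected term dominates $v(\zeta\sigma)-v(\sigma)$. So letting the unselected terms decrease linearly to zero is an isotopy. Each selected term is much smaller than the previous one, so $\mathcal K$ is an iterated torus knot. If $d\nmid d'$, its first stage is the torus knot $T(d/d_1,d'/d_1)$, where $d_1=\gcd(d,d')$.

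\medskip\noindent\emph{Signatures.} The $(m,l)$-cable of a knot $\mathcal K'$, with $m\geqslant2$ strands, has signature function
$$\operatorname{sign}_{\mathcal K'}(\zeta^m)+\operatorname{sign}_{T(m,l)}(\zeta)$$
by \cite{Li}. If this sum vanishes, the second term is invariant under multiplication of $\zeta$ by the $m$-th roots of unity. This term jumps exactly at the $\zeta$ with $\zeta^{ml}=1$, $\zeta^m\ne1$ and $\zeta^l\neq1$. For $|l|\geqslant2$ this set is not invariant. So $T(m,l)$ is trivial and $\operatorname{sign}_{\mathcal K'}$ vanishes. By induction the first stage of $\mathcal K$ is trivial. Hence $d\mid d'$ or $d'\mid d$.
\end{proof}

\begin{proposition}\label{prop:one}
If $k=1$, then $f\sim xy+z^n$.
\end{proposition}

\begin{proof}
Take an integral presentation with $\deg\gamma$ minimal. By Lemma \ref{lem:end} it suffices to show that $\gamma$ is constant. Suppose $\gamma(c)=0$.

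The differences of the roots of $P$, multiplied by $2\pi i$, are periods of the form $dx\wedge dw/x=\pm\gamma\omega$. The periods of $\omega$ are bounded near $c$, since $\F_c$ is smooth or has a singularity $A_{n-1}$. So the roots have a common limit. After a translation of $w$ we have $P(c,w)=w^n$.

If $\bar w=0$, replacing $w$ by $w/(t-c)$ lowers $\deg\gamma$. So $\bar w\ne0$, and $\bar x\bar y=\bar w^n$ shows that $\bar y\neq0$. The lines of $\F_t$ contained in $\{x=0\}$ or in $\{y=0\}$ meet $C_t$. Hence $\bar x,\bar y,\bar w$ have zeros, and they are non-constant. They are pairwise algebraically dependent, since $J$ vanishes on $\F_c$. By Lemma \ref{lem:disk} they are polynomials in a ruling $s$, and Lemma \ref{lem:knot} applies.

We may exchange $x$ with $y$, after dividing $y$ by its factors $t-c'$. This gives an integral presentation with the same $w$, the same $P$ and, up to sign, the same $\gamma$. So we may assume $d\mid d'$. As $d$ is prime to $n$, it then divides $\deg\bar w=(d+d')/n$. Replacing $w$ by a suitable $w-\lambda x^m$, with $m\geqslant1$, keeps $P$ and $\gamma$ and lowers $\deg\bar w$. The whole argument applies to the new presentation, so $\deg\bar w$ can be lowered indefinitely. This is absurd.
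\end{proof}

\section{Topological equivalence}
\label{sec:topo}

\begin{proof}[Proof of the theorem]
After a translation we may assume $\Baff\subset\{0\}$. Proposition \ref{prop:zero} lists the possibilities for $\F_0$. Sections \ref{sec:cusp} and \ref{sec:gen} exclude two of them. A cone gives a weighted homogeneous polynomial by Proposition \ref{prop:cone}. A ruled fiber gives $x$, $xy+z^n$ or the third normal form, according as $k=0$, $k=1$ or $k\geqslant2$.

Conversely, let $f$ be weighted homogeneous with an isolated critical point. Its only critical value is $0$. Its fibers over a bounded disk are transverse to all large weighted spheres, so $\Binf=\varnothing$.

For the third normal form, $\partial_yf=\partial_zf=0$ forces $x=a_i$ and $z=0$. So there are $k$ critical points, all on $\F_0$. Consider $\Pp^1_x\times\Pp^1_z\times\Cc_t$, and blow up the smooth curves $\{x=a_i,\ t=c_ig'(a_i)z^{n_i}\}$. Then $X$ is the complement of the strict transforms of the divisors $x=\infty$, $z=\infty$ and $x=a_i$. These form a normal crossing divisor whose strata are smooth over $\Cc_t$. Hence $\Binf=\varnothing$.
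\end{proof}

\begin{proof}[Proof of the corollary]
Topological equivalence preserves regularity at infinity. By \cite{AC} it also preserves critical points. So $f$ satisfies the hypothesis of the theorem and has exactly one critical point. It is therefore equivalent to a weighted homogeneous polynomial.

Suppose $f\approx\varphi$ with $\varphi$ simple. The singularities of their zero fibers have the same finite local fundamental group, so they are Du Val singularities of the same type. For the type $A$, Proposition \ref{prop:one} gives $f\sim\varphi$. For the types $D$ and $E$, the type determines the weights. Every weighted homogeneous polynomial with these weights and an isolated critical point is brought to the normal form by a graded change of coordinates \cite[\S13]{AGV}.
\end{proof}

\end{document}
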